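\documentclass[onefignum,onetabnum]{siamart190516}
\usepackage{amsmath,amssymb}
\newsiamremark{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\br}[2]{\langle #1,#2\rangle}

\title{Loss of positivity of the Jacobian for an energy minimizer in three-dimensional nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we give a negative answer to Ball's question of whether energy minimizers in nonlinear elasticity have a Jacobian bounded away from zero. For any $p>3$ and $\kappa>0$, we construct a smooth, frame-indifferent, polyconvex and strongly elliptic stored energy for a homogeneous body, with $W(F)\ge c(|F|^p+(\det F)^{-\kappa})$. We also construct boundary data on the unit ball of $\R^3$, given by a smooth diffeomorphism. The resulting displacement problem has a unique minimizer. It is a $C^1$ homeomorphism, and its gradient vanishes at the center of the ball. The construction is based on the joint convexity of singular energy densities of deGennes type, which makes the problem convex in the inverse deformation. The material is anisotropic, and the question for isotropic materials remains open.
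\end{abstract}

\section{Introduction}\label{sec:intro}

An elastic body resists compression to zero volume. In the variational theory, this is expressed by a stored energy that blows up as the Jacobian of the deformation tends to zero. For a homogeneous body occupying the unit ball $B\subset\R^3$, the displacement problem is to minimize
\begin{equation}\label{energy}
I(u)=\int_B W(Du)\,dx\quad\text{over}\quad
\mathcal A=\{u\in W^{1,1}(B;\R^3)\mid u=u_0\text{ on }\partial B\}.
\end{equation}
Here $W(F)=+\infty$ if $\det F\le0$. On $\{\det F>0\}$, we require $W$ to be smooth and to have the following properties, with $p>3$ and $\kappa>0$.
\begin{itemize}
\item[(H1)] $W(RF)=W(F)$ for all $R\in SO(3)$.
\item[(H2)] $W$ is polyconvex, i.e., a convex function of $(F,\adj F,\det F)$, and strongly elliptic, i.e., $D^2W(F)[a\otimes b,a\otimes b]>0$ for $a,b\ne0$.
\item[(H3)] $W(F)\ge c\,(|F|^p+(\det F)^{-\kappa})$.
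\item[(H4)] $|DW(F)F^T|+|F^TDW(F)|\le C(W(F)+1)$.
\end{itemize}
Under these conditions a minimizer exists whenever the infimum is finite \cite{Ball77}, and it has $\det Du>0$ almost everywhere. The bounds in (H4) are the growth conditions under which weak forms of the equilibrium equations are derived in \cite{Ball02}. Ball \cite[Problem 6]{Ball02} asked whether, under reasonable growth conditions on $W$, minimizers satisfy
\begin{equation}\label{positivity}
\operatorname*{ess\,inf}_B\ \det Du>0 .
\end{equation}

There have been several partial results in both directions. The property holds in one dimension; see the discussion in \cite{Ball02}. For a class of planar energies, Bauman, Owen and Phillips \cite{BOP1} proved that solutions with a H\"older continuous gradient have a positive Jacobian. Healey and Kr\"omer \cite{HK} obtained \eqref{positivity} when the energy also controls second derivatives. On the negative side, a planar equilibrium whose Jacobian vanishes at one point was found in \cite{BOP2}, and Bevan and Yan \cite{BY} proved minimality of such a solution within a subclass of the admissible maps. The boundary data in these works cover the circle twice, so the deformation is not injective. The singular minimizers of Foss, Hrusa and Mizel \cite{FHM} are injective, but their singularity lies on the boundary and is forced by a change of opening angle. To our knowledge, no interior counterexample has been given for a homogeneous body with smooth, injective boundary data.

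In this paper, we construct such a counterexample for every $p>3$ and $\kappa>0$ (Theorem~\ref{main}). The minimizer is unique in the whole class $\mathcal A$, and its Jacobian is comparable to a positive power of $|x|$. Thus no power-law barrier is strong enough to ensure \eqref{positivity}.

Our starting point is an idea used by Dong, Wang, Wise and Zhang \cite{DWWZ} for a ternary Cahn--Hilliard system. The deGennes density $|v|^2/d$ is jointly convex in $(v,d)$. Hence a gradient energy with a singular coefficient can be treated as one convex functional, whose unique minimizer is identified by its equation. We apply this with $v=\adj F$ and $d=\det F$, using the density $N(v)^q/d^{\,q-1}$ for a norm $N$. By the inverse deformation correspondence of Shield \cite{Shield}, the problem then becomes convex in $u^{-1}$. In \cite{DWWZ}, the barrier yields positivity on a fixed grid, with a bound that degenerates as the grid is refined. In our continuum problem, the same convexity shows that a deformation with a vanishing Jacobian is the minimizer.

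The main difficulty is to find the norm $N$. Non-Lipschitz minimizers of convex integrals were constructed by \v Sver\'ak and Yan \cite{SY} for maps from $\R^3$ to $\R^5$, and Lipschitz singular minimizers by Mooney and Savin \cite{MS} for maps from $\R^3$ to $\R^2$. We follow their strategy of prescribing a homogeneous map and its stress first, and finding the integrand afterwards. However, our map has to be a homeomorphism of $\R^3$ with an unbounded Jacobian, and our integrand has to be invariant under rotations. We achieve this by combining a degenerate scalar solution, modeled on the building block of \cite{MS}, with an in-plane deformation that supplies strict convexity where the scalar solution does not.

The paper proceeds as follows. In Section~\ref{sec:convex}, we pass from a norm to a stored energy, and give a criterion for the existence of the norm. In Section~\ref{sec:fields}, we construct a family of homogeneous equilibrium fields. The criterion is verified for one of them in Section~\ref{sec:support}. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:conclusion} contains concluding remarks.

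\section{Existence of a polyconvex stored energy}\label{sec:convex}

Throughout the paper, $p>3$ and $q=3+3\kappa>3$ are fixed. We write $K:L=\tr(K^TL)$, and $c,C$ denote positive constants that may change from line to line. A norm $N$ on $\R^{3\times3}$ is called \emph{admissible} if it is smooth away from $0$, if $N(GR)=N(G)$ for all $R\in O(3)$, and if $\Phi:=N^q/q$ has a positive definite Hessian away from $0$.

\begin{proposition}\label{prop:W}
Let $N$ be admissible. Let $\zeta:[0,\infty)\to[0,\infty)$ be smooth, convex and zero near $0$, with $\zeta(s)-s^p$ constant for large $s$. Then
\begin{equation}\label{defW}
W(F):=\det F\;\Phi(F^{-1})+\zeta(|F|)=\frac{N(\adj F)^q}{q\,(\det F)^{q-1}}+\zeta(|F|)
\end{equation}
is smooth on $\{\det F>0\}$ and satisfies {\rm(H1)--(H4)}.
\end{proposition}

\begin{proof}
(H1) follows from the invariance of $N$. For $d>0$, the second derivative of $(K,d)\mapsto d\,\Phi(K/d)$ in the direction $(K_1,d_1)$ is
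\[
d^{-1}D^2\Phi(G)[K_1-d_1G,\,K_1-d_1G]\ge0,\qquad G=K/d .
\]
Hence $W$ is polyconvex. Along a line $F+s\,a\otimes b$, both $\adj F$ and $\det F$ are affine, and $K_1-d_1G=-d\,G(a\otimes b)G\ne0$. This gives strong ellipticity.

Since $\Phi(G)\ge c(\det G)^{q/3}$, the first term of $W$ is at least $c(\det F)^{-\kappa}$. This bound, together with the growth of $\zeta$, gives (H3). Finally, the first term contributes $\det F\,(\Phi I-G^TD\Phi)$ to $DW\,F^T$ and $\det F\,(\Phi I-D\Phi\,G^T)$ to $F^TDW$, where $G=F^{-1}$. Thus (H4) follows from $|G||D\Phi|\le C\Phi$ and $s\zeta'(s)\le C(\zeta(s)+1)$.
\end{proof}

The next lemma is an invariant version of the extension results in \cite{Ghomi,MS}. We include the short proof.

\begin{lemma}[Existence of an admissible norm]\label{lem:ext}
Let $\cK\subset\R^{3\times3}$ be a compact smooth embedded submanifold, and let $\nu:\cK\to\R^{3\times3}$ be smooth. Assume that for $G,\bar G\in\cK$ and $R\in O(3)$, we have $GR\in\cK$, $\nu(GR)=\nu(G)R$, $\nu(G):G=1$ and
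\begin{equation}\label{support}
1-\nu(G):\bar G\ge c\,|G-\bar G|^2 .
\end{equation}
Then there is an admissible norm with $N=1$ and $DN=\nu$ on $\cK$.
\end{lemma}

\begin{proof}
By \eqref{support}, $\nu$ is normal to $\cK$. Let $\pi$ be the nearest point projection onto $\cK$, and set $\Phi_1(G)=\nu(\pi G):G+\Lambda|G-\pi G|^2$ near $\cK$. Then $\Phi_1=1$ and $D\Phi_1=\nu$ on $\cK$. Along a curve $G(s)$ in $\cK$, \eqref{support} gives $D^2\Phi_1[G_s,G_s]=-\nu:G_{ss}\ge2c|G_s|^2$. Hence $D^2\Phi_1$ is positive definite on $\cK$ for large $\Lambda$.

On a thin closed tubular neighborhood $\mathcal U$ of $\cK$, it follows that
\[
\Phi_1(\bar G)\ge\Phi_1(G)+D\Phi_1(G):(\bar G-G)+c_1|\bar G-G|^2,\qquad G,\bar G\in\mathcal U,
\]
for some $c_1>0$. For nearby points this comes from the Hessian bound, and for the others from \eqref{support} and continuity. The maximum of the right side over $G\in\mathcal U$ defines a uniformly convex function $\Phi_2$ on $\R^{3\times3}$ that equals $\Phi_1$ on $\mathcal U$.

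Take a cutoff $\chi$, equal to $1$ near $\cK$ and supported in the interior of $\mathcal U$, and a mollification $\Phi_3$ of $\Phi_2$. If the mollification is fine enough, then $\chi\Phi_2+(1-\chi)\Phi_3$ is smooth and uniformly convex, because $\Phi_3\to\Phi_2$ in $C^2$ on the support of $\chi$. Average this function over the right action of $O(3)$. The result $\Phi_4$ is even, and it still satisfies $\Phi_4=1$ and $D\Phi_4=\nu\neq0$ on $\cK$. Therefore $\{\Phi_4\le1\}$ is a smooth symmetric convex body with positive curvature, and its gauge $N$ is admissible. Since $\nu(G):G=1$, we have $DN=\nu$ on $\cK$.
\end{proof}

\section{Homogeneous equilibrium fields}\label{sec:fields}

\subsection{Notation for axisymmetric fields}

We work in the deformed configuration, with points $y=(y',z)\in\R^2\times\R$. Let $\rho=|y'|$, $r=|y|$ and $\theta=y/r$. Let $\vartheta$ be the polar angle and $\varphi$ the azimuth, and define
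\[
\xi=\frac{z^2}{r^2}=\cos^2\vartheta,\qquad \omega=\frac{\rho z}{r^2}=\cos\vartheta\sin\vartheta,\qquad t=\frac z\rho .
\]
A prime denotes $d/d\xi$ and a dot denotes $d/dt$. For a function $k(\xi)$, we set
\[
\cD k=k-\xi(1-\xi)k',\qquad \cN k=(1-2\xi)k+2\xi(1-\xi)k' .
\]
The following identities will be used repeatedly:
\begin{equation}\label{calculus}
\rho\,\partial_\rho k=-2\xi(1-\xi)k',\quad \rho\,\partial_zk=\dot k=2\omega(1-\xi)k',\quad \rho\,\partial_z(\omega k)=(1-\xi)\cN k .
\end{equation}

A matrix field $K$ on $S^2$ is called \emph{axial} of class $C^j$ if, in the frame $(e_\rho,e_\varphi,e_z)$, its off-diagonal entries with an index $\varphi$ vanish, and
\[
K_{\rho\rho},\quad K_{zz},\quad \frac{K_{\rho\rho}-K_{\varphi\varphi}}{1-\xi},\quad \frac{K_{\rho z}}\omega,\quad \frac{K_{z\rho}}\omega
\]
are $C^j$ functions of $\xi\in[0,1]$. Such a field is even and $C^j$ on $S^2$. For a symmetric traceless axial field, we write
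\[
K_0=K_{zz},\qquad K_1=K_{\rho z},\qquad K_2=K_{\rho\rho}-K_{\varphi\varphi}.
\]
If $L$ is another such field, and the azimuths of $\theta$ and $\bar\theta$ differ by $\varphi$, then
\begin{equation}\label{product}
K(\theta):L(\bar\theta)=\tfrac32K_0\bar L_0+2K_1\bar L_1\cos\varphi+\tfrac12K_2\bar L_2\cos2\varphi .
\end{equation}
Here and below, a bar means evaluation at $\bar\theta$.

\begin{lemma}\label{lem:D}
For $j\ge2$, let $\mathcal Y_j=\{k\in C^j[0,1]\mid \xi(1-\xi)k'\in C^j[0,1]\}$, with the graph norm. Then $\cD$ is an isomorphism from $\mathcal Y_j$ onto $\{l\in C^j[0,1]\mid l'(0)=0\}$.
\end{lemma}

\begin{proof}
Clearly $(\cD k)'(0)=0$. The solutions of $\cD k=0$ are multiples of the unbounded function $\xi/(1-\xi)$, so $\cD$ is injective. Given $l$, a solution of $\cD k=l$ is
\[
k=l(0)+\frac{J}{1-\xi},\qquad J(\xi)=\xi\int_\xi^1\frac{l(\tau)-l(0)}{\tau^2}\,d\tau .
\]
Since $J''=-l'/\xi\in C^{j-2}$, we have $k\in C^j$ near $0$. Near $1$, $J$ is $C^{j+1}$ and $J(1)=0$, so $k\in C^j$ there too. The equation then gives $k\in\mathcal Y_j$.
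\end{proof}

\subsection{Construction of the fields}

Fix $f,g,\psi\in C^\infty[0,1]$. For small parameters $\eps,\lambda,\alpha$, set $m=(q-1)\eps$ and $A=\operatorname{diag}(1,1,\lambda)$. Define
\begin{equation}\label{defX}
X=Ve_\rho+Ue_z,\qquad V=\rho\,r^{-\eps}(1-\eps f-\alpha\xi^2),\qquad U=z\,r^{-\eps}(1-\eps g).
\end{equation}
The gradient $G=DX$ has the entries $G_{\rho\rho}=V_\rho$, $G_{\rho z}=V_z$, $G_{z\rho}=U_\rho$, $G_{zz}=U_z$ and $G_{\varphi\varphi}=V/\rho$.

Given a function $a(\xi)$, and with $\Psi=\rho^2r^{-m}(\lambda/2-\eps\lambda f-\eps\psi)$, define a stress $S$ by
\begin{equation}\label{defS}
\begin{gathered}
S_{\rho\rho}=r^{-m}a,\qquad S_{z\rho}=-\Psi_z/\rho,\qquad S_{zz}=\Psi_\rho/\rho,\\
S_{\rho z}=\frac{V_zS_{\rho\rho}+U_zS_{z\rho}-U_\rho S_{zz}}{V_\rho},\qquad
S_{\varphi\varphi}=\partial_\rho(\rho S_{\rho\rho})+\rho\,\partial_zS_{\rho z}.
\end{gathered}
\end{equation}
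The fields $G$ and $S$ are homogeneous of degrees $-\eps$ and $-m$, and they are axial on $S^2$ by \eqref{calculus}. The formulas are arranged so that
\begin{equation}\label{equil}
\dv S=0\ \text{ in }\R^3\setminus\{0\},\qquad G^TS\ \text{ is symmetric},
\end{equation}
where the divergence is taken row by row. If $S$ is to equal $D\Phi(G)$, then $w:=S:G$ must also satisfy
\begin{equation}\label{exact}
dw=q\,S:dG .
\end{equation}

\begin{lemma}\label{lem:exact}
For $(\eps,\lambda)$ near $(0,0)$, there are $a\in C^\infty[0,1]$ and $\alpha\in\R$ for which \eqref{exact} holds. The map $(\eps,\lambda)\mapsto(a,\alpha)\in\mathcal Y_4\times\R$ is smooth, and $(a,\alpha)=(1,0)$ when $\eps=0$.
\end{lemma}

\begin{proof}
The radial component of \eqref{exact} holds because $m+\eps=q\eps$. Both sides of the azimuthal component vanish for axial fields. It is therefore enough to solve, on $r=1$,
\[
\mathcal E(a,\alpha,\eps,\lambda):=w(\xi)-q\int_0^\xi S:G'\,d\tau-(2+\lambda)=0 .
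\]
The derivative of $a$ enters only through $\xi(1-\xi)a'$, and $\omega\omega'$ is smooth. Hence $\mathcal E$ is a smooth map into $C^4[0,1]$, defined near $(1,0,0,0)\in\mathcal Y_4\times\R^3$. At $(1,0,0,\lambda)$ we have $G=I$, $S=A$ and $\mathcal E=0$.

At $(1,0,0,0)$, we have $\partial_a\mathcal E=2\cD$. Moreover, $\partial_\alpha S_{\rho z}=\partial_\alpha V_z=-4\xi(1-\xi)\omega$, while the diagonal entries of $\partial_\alpha G$ are $O(\xi^2)$. Therefore
\[
\partial_\alpha\mathcal E=(1-\xi)\,\cN\big({-4\xi(1-\xi)}\big)+O(\xi^2)=-12\xi+O(\xi^2).
\]
By Lemma~\ref{lem:D}, $\partial_{(a,\alpha)}\mathcal E$ is an isomorphism, and the implicit function theorem applies.

It remains to show that $a$ is smooth. We have $w=w_0+w_1a+w_2\,\xi(1-\xi)a'$ with smooth coefficients, where $w_1$ and $-w_2$ are close to $2$. Suppose $a\in\mathcal Y_j$. Then $\mathcal E=0$ gives $w\in C^{j+1}$, so that
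\[
\xi(1-\xi)a'=\mu a+l,\qquad l\in C^{j+1},
\]
with $\mu$ smooth and close to $1$. Thus $a$ is $C^{j+1}$ in $(0,1)$. Near each endpoint, we multiply $a$ by a smooth positive integrating factor to make the coefficient constant.

Near $0$, the equation becomes $\xi a'=\mu_0a+l$ with $\mu_0<2$. Since $a''$ is bounded, $a''(\xi)=\int_0^1\tau^{1-\mu_0}l''(\tau\xi)\,d\tau$. Near $1$, in the variable $s=1-\xi$, it becomes $sa_s+\mu_1a=l$ with $\mu_1>0$, and so $a=\int_0^1\tau^{\mu_1-1}l(\tau s)\,d\tau$. In both cases $a\in C^{j+1}$. Hence $a\in\mathcal Y_{j+1}$, and induction completes the proof.
\end{proof}

\subsection{Linearization}

For the fields of Lemma~\ref{lem:exact}, write
\[
G=I-\eps H+O(\eps^2),\qquad S=A-\eps\Gamma+O(\eps^2).
\]
Then $H-I\log r$ and $\Gamma-(q-1)A\log r$ are homogeneous of degree $0$. By \eqref{equil} and \eqref{exact},
\begin{equation}\label{lin}
\dv\Gamma=0,\qquad \Gamma+H^TA\ \text{ is symmetric},\qquad \tr\Gamma=(q-1)\,A:H+\text{const}.
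\end{equation}
Let $\Omega$ be the skew axial field with $\Omega_{\rho z}=(H_{\rho z}-\lambda H_{z\rho})/(1+\lambda)$, so that $A(H-\Omega)$ is symmetric. We introduce the reduced strain and stress
\begin{equation}\label{defEs}
E=\tfrac12(H+H^T)-\tfrac13(\tr H)I,\qquad \sigma=\Gamma-A\Omega-\frac{\tr\Gamma}{\tr A}\,A .
\end{equation}
Both are symmetric, traceless and homogeneous of degree $0$. As axial fields of class $C^3$, they depend smoothly on $\lambda$. We also set
\[
n=1+2(1-\xi)f',\qquad b=1-\xi n=(1-\xi)(1-2\xi f').
\]

\begin{lemma}\label{lem:lin}
Assume that $n(0)=n'(0)$, and that $\psi$ is a multiple of $t^2$ near $\xi=0$. Then
\begin{equation}\label{comp}
\begin{gathered}
E_2=b+O(\lambda),\qquad 2E_1=\omega\big(n+1-2\xi g'+O(\lambda)\big),\\
\sigma_1=-\dot\psi-\lambda\omega\big(\tfrac{q-3}2+O(\lambda)\big),
\end{gathered}
\end{equation}
with errors in $C^3[0,1]$. When $\lambda=0$, we have $H=D\big(y\log r+(fy',gz)\big)$, $\sigma_0=2\psi-t\dot\psi$, and
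\begin{equation}\label{hoop}
\cD\big(\sigma_2+(q-1)b\big)=-(1-\xi)\big(\cN n+\xi\sigma_0'+\cN(\sigma_1/\omega)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha=\eps\alpha_1(\lambda)+O(\eps^2)$. Then $H$ has the stated form for every $\lambda$, with $f+\alpha_1\xi^2$ in place of $f$. We make this replacement in $n$ and $b$ for the moment, so that
\[
H_{\rho\rho}-H_{\varphi\varphi}=b,\qquad H_{\rho z}=\omega n,\qquad H_{z\rho}=\omega(1-2\xi g').
\]
Let $\lambda=0$. From \eqref{defS} and \eqref{defEs}, we get $\sigma_0=\Gamma_{zz}=2\psi-t\dot\psi$ and $\sigma_1=\Gamma_{z\rho}=-\dot\psi$. From \eqref{lin} and \eqref{defEs}, we get
\[
\Gamma_{\rho z}=\sigma_1+\omega n,\qquad \Gamma_{\rho\rho}=\tfrac12(\sigma_2-\sigma_0)+\tfrac{q-1}2A:H+\text{const}.
\]
Also, $A:H=2\log r+2f+b$, so $\rho\,\partial_\rho(A:H)=2\cD b$. The radial equation $\rho\,\partial_\rho\Gamma_{\rho\rho}+\sigma_2+\rho\,\partial_z\Gamma_{\rho z}=0$ now becomes \eqref{hoop}.

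Near $\xi=0$, we have $\sigma_0=0$, and $\sigma_1/\omega$ is a multiple of $(1-\xi)^{-1}=\cN\big((1-\xi)^{-1}\big)$. Hence the derivative of the right side of \eqref{hoop} at $0$ is $3(n(0)-n'(0))$, and it must vanish by Lemma~\ref{lem:D}. The replacement of $f$ added $4\alpha_1\xi(1-\xi)$ to $n$. It follows that $\alpha_1(0)=0$, and thus $\alpha_1=O(\lambda)$.

For general $\lambda$, with the original $n$, \eqref{defS} gives $\Gamma_{z\rho}=-\dot\psi-\lambda\omega\big(\frac{q-1}2+n-1\big)$. Since $\sigma_1=\Gamma_{z\rho}+\lambda\Omega_{\rho z}$ and $\Omega_{\rho z}=\omega(n+O(\lambda))$, we arrive at \eqref{comp}.
\end{proof}

\section{Strict convexity along the gradient image}\label{sec:support}

All the fields are even, so we regard $\theta$ as a point of $\R P^2$, and use the distance $d(\theta,\bar\theta)=|\theta\otimes\theta-\bar\theta\otimes\bar\theta|$. We may assume that $\vartheta,\bar\vartheta\in[0,\pi/2]$. For two functions $k,l$ of the polar angle, define
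\[
\br kl:=\int_\vartheta^{\bar\vartheta}\big(k-k(\vartheta)\big)\,dl .
\]
If $k$ and $l$ are Lipschitz in $\vartheta$, then $|\br kl|\le C(\vartheta-\bar\vartheta)^2$. If their derivatives have the same sign and stay away from zero, then $\br kl\ge c(\vartheta-\bar\vartheta)^2$. The same statements hold with $\xi$ in place of $\vartheta$.

\subsection{A degenerate scalar solution}

Given functions $h(t)$ and $\psi_*(t)$, the scalar function $\rho h$ has the gradient $(h-t\dot h)e_\rho+\dot he_z$. We pair it with the divergence-free field $-\dot\psi_*e_\rho+Ye_z$, where $Y=2\psi_*-t\dot\psi_*$, and set
\[
\cB_*:=\br Y{\dot h}-\br{\dot\psi_*}{h-t\dot h}.
\]

\begin{lemma}\label{lem:scalar}
For any $\xi_0\in(0,1/8)$, there are $h$ and $\psi_*$ with the following properties.
\begin{enumerate}
\item $h/t$ and $\psi_*$ are smooth functions of $\xi\in[0,1]$, constant near $\xi=1$, and $\psi_*=t^2$ for $\xi\le1-\xi_0$.
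\item For $t\ge0$, we have $\dot\psi_*\ge0$ and $h-t\dot h\le0$. Both inequalities are strict if $0<\xi\le1-\xi_0$.
\item $\cB_*\ge0$, and $\cB_*\ge c(\xi-\bar\xi)^2$ if $\min(\xi,\bar\xi)\le1-\xi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $T>0$ with $T^2/(1+T^2)>1-\xi_0$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,T]$ and to $0$ on $[2T,\infty)$. Put $\psi_*(t)=\int_0^t2\tau\chi(\tau)\,d\tau$.

Let $h_+$ be smooth and odd, positive on $(0,T)$ and zero on $[T,\infty)$, with $\dot h_+(0)>0$. For $L\ge10T$, let $h_-\ge0$ be smooth and supported in $[L,2L]$, with $\int_0^\infty\tau h_-=\int_0^\infty\tau h_+$. Then $\int h_-\le C/L$. Define the odd function $h$ by $\ddot h=h_+-h_-$ for $t\ge0$ and $\dot h(0)=0$. Since $h-t\dot h=-\int_0^t\tau\ddot h$, properties (1) and (2) follow.

For (3), a direct calculation gives
\[
\cB_*=\int_t^{\bar t}\ddot h(\tau)\,k(t,\tau)\,d\tau,\qquad k(t,\tau)=2\psi_*(\tau)-2\psi_*(t)-(\tau-t)\dot\psi_*(t).
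\]
Let $\tau\in[0,T]$. If $t\le T$, then $k=2\tau(\tau-t)$. If $t>T$, then
\[
\psi_*(t)-\psi_*(\tau)\ge\chi(t)(t^2-\tau^2)+(1-\chi(t))(T^2-\tau^2),
\]
which gives $k\le-2\tau(T-\tau)$. Therefore the contribution of $h_+$ is at least
\[
\cB_+:=\int_{t\wedge T}^{\bar t\wedge T}2\tau\,h_+(\tau)\,(\tau-t\wedge T)\,d\tau\ge0 .
\]
We have $h_+(\tau)\ge c\tau$ on each interval $[0,T_1]$ with $T_1<T$. Hence $\cB_+\ge c(t^2-\bar t^{\,2})^2$ for $t,\bar t\le T_1$, and it follows that $\cB_+$ satisfies (3). We now show that $\cB_*\ge\cB_+/2$ for large $L$. Let $\tau\ge L$.

Case 1: $t\ge2T$. Then $k=0$, and $h_-$ does not contribute.

Case 2: $T/2\le t<2T$. Then $k\le\chi(t)\big(8T^2-2t(\tau-t)\big)\le0$. The function $h_-$ contributes only if $\bar t>L>t$, so its contribution is nonnegative.

Case 3: $t<T/2$. Again we may assume that $\bar t>L$. Since $k\le8T^2$, the contribution of $h_-$ is at least $-C/L$. Meanwhile, $\cB_+\ge\int_{T/2}^T2\tau h_+(\tau)(\tau-T/2)\,d\tau$, which is positive and independent of $L$.
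\end{proof}

\subsection{The linearized inequality}

The one-form $\sigma:dE$ is a smooth function of $\xi$ times $d\xi$. Hence
\[
\cB(\theta,\bar\theta):=\int_\theta^{\bar\theta}\big(\sigma-\sigma(\theta)\big):dE
\]
does not depend on the path in $\R P^2$.

\begin{proposition}\label{prop:lin}
There are $f,g,\psi$ as in Lemma~\ref{lem:lin} such that, for each sufficiently small $\lambda>0$, we have $\cB(\theta,\bar\theta)\ge c_\lambda\,d(\theta,\bar\theta)^2$ with $c_\lambda>0$.
\end{proposition}

\begin{proof}
Set $\cB^0=\frac32\br{\sigma_0}{E_0}+2\br{\sigma_1}{E_1}+\frac12\br{\sigma_2}{E_2}$. By \eqref{product},
\begin{align}
\cB&=\cB^0+2\sigma_1\bar E_1(1-\cos\varphi)+\tfrac12\sigma_2\bar E_2(1-\cos2\varphi),\label{Bsplit}\\
d^2&=2\sin^2(\vartheta-\bar\vartheta)+4\omega\bar\omega(1-\cos\varphi)+(1-\xi)(1-\bar\xi)(1-\cos2\varphi).\label{dsplit}
\end{align}
We will choose $f$, $\xi_0$, two amplitudes $\delta$ and $M$, and finally $\lambda$, in this order.

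\emph{Step 1: the in-plane deformation.} Choose a polynomial $n$ with
\[
n(0)=n'(0)=-q,\qquad n(1)=1,\qquad n'(1)=-1+\frac1{4(q-1)} .
\]
Define the polynomials $f$ and $g_*$, up to constants, by $2(1-\xi)f'=n-1$ and $2\xi g_*'=n+q$. Then $b(0)=1$, $b(1)=0$ and $b'(1)=-1/(4(q-1))$. By Lemma~\ref{lem:D}, there is a smooth $\sigma_*$ with
\[
\cD\big(\sigma_*+(q-1)b\big)=-(1-\xi)\cN n .
\]
Evaluating this equation at the endpoints gives $\sigma_*(0)=1$ and $\sigma_*(1)=0$. Since $(\cD k)'(1)=2k'(1)$ and $\cN n(1)=-1$, we also get $\sigma_*'(1)=-1/4$. Fix $\xi_0\in(0,1/8)$ such that
\begin{equation}\label{ends}
\sigma_*,\,b>0\ \text{ on }J_0:=[0,2\xi_0],\qquad \sigma_*',\,b'<0\ \text{ on }J_1:=[1-2\xi_0,1].
\end{equation}
Take $h,\psi_*$ from Lemma~\ref{lem:scalar}. Fix $\xi_1\in(1-\xi_0,1)$ such that $h/t$ and $\psi_*$ are constant on $J_2:=[\xi_1,1]$. For $0<\delta<1<M$, we set
\[
\psi=\delta\psi_*,\qquad g=g_*+Mh/t .
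\]
By \eqref{comp},
\begin{equation}\label{shear}
\sigma_1=-\delta\dot\psi_*-\lambda\omega\big(\tfrac{q-3}2+O(\lambda)\big),\quad
2E_1=M(h-t\dot h)-\omega\big(q-1+O(\lambda)\big).
\end{equation}

\emph{Step 2: the term $\cB^0$ for $\lambda=0$.} By \eqref{hoop}, $\sigma_2$ is independent of $M$, and $\sigma_2=\sigma_*+O(\delta)$ in $C^1$. Hence $\sigma_2$ has the signs in \eqref{ends} for small $\delta$. Moreover, $\sigma_0=\delta Y$ and $E_0=e+\frac23M\dot h$, where $e(\xi)$ is smooth and independent of $\delta$ and $M$. Therefore
\[
\cB^0=M\delta\,\cB_*+\tfrac12\br{\sigma_2}b+\tfrac32\delta\br Ye+(q-1)\delta\br{\dot\psi_*}\omega .
\]
If $\xi,\bar\xi\in J_0$, then $\br{\dot\psi_*}\omega=\br{2t}\omega\ge c(\vartheta-\bar\vartheta)^2$. If $\xi,\bar\xi\in J_2$, this bracket vanishes. For all other pairs, $|\xi-\bar\xi|=|\sin(\vartheta-\bar\vartheta)|\sin(\vartheta+\bar\vartheta)$ is comparable to $|\vartheta-\bar\vartheta|$, so the bracket is $O((\xi-\bar\xi)^2)$.

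The brackets $\br{\sigma_2}b$ and $\br Ye$ are always $O((\xi-\bar\xi)^2)$, and $\br{\sigma_2}b\ge c(\xi-\bar\xi)^2$ on $J_1$. Since $\cB_*\ge0$, we can fix $\delta$ so small that
\begin{equation}\label{B1}
\cB^0\ge c(\xi-\bar\xi)^2\quad\text{if }\xi,\bar\xi\in J_1 .
\end{equation}
For all large $M$, Lemma~\ref{lem:scalar}(3) and the above bounds then give, with $c$ independent of $M$,
\begin{align}
\cB^0&\ge cM(\xi-\bar\xi)^2&&\text{if }\min(\xi,\bar\xi)\le1-\xi_0,\label{B2}\\
\cB^0&\ge c(\vartheta-\bar\vartheta)^2&&\text{unless }\xi,\bar\xi\in J_2.\label{B3}
\end{align}

\emph{Step 3: the choice of $M$.} Call a pair \emph{mixed} if $\xi$ and $\bar\xi$ are neither both in $J_0$ nor both in $J_1$. For such a pair, either $|\xi-\bar\xi|\ge\xi_0$, or $\xi,\bar\xi\in[\xi_0,1-\xi_0]$. In the first case $\cB^0\ge cM$ by \eqref{B2}. In the second case $\sigma_1\bar E_1\ge cM$ by \eqref{shear} and Lemma~\ref{lem:scalar}(2). Since $\sigma_2\bar E_2$ is independent of $M$ at $\lambda=0$, we can fix $M$ so that
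\begin{equation}\label{mixed}
\max\{\cB^0,\ \sigma_1\bar E_1\}\ge4\big(|\sigma_2\bar E_2|+1\big)\quad\text{for mixed pairs},
\end{equation}
for all sufficiently small $\lambda\ge0$.

\emph{Step 4: the choice of $\lambda$.} Let $\lambda>0$ be small. Since $q>3$, \eqref{shear} and Lemma~\ref{lem:scalar}(2) give
\begin{equation}\label{F1}
\sigma_1\bar E_1\ge c\lambda\,\omega\bar\omega\quad\text{for all pairs}.
\end{equation}
The term $\cB^0$ differs from its value at $\lambda=0$ by $O(\lambda)(\vartheta-\bar\vartheta)^2$, so \eqref{B3} persists. Now let $\xi,\bar\xi\in J_2$. At $\lambda=0$, we have $\br{\sigma_1}{E_1}=0$. The other two brackets in $\cB^0$ change only by $O(\lambda)(\xi-\bar\xi)^2$, so their contribution remains nonnegative by \eqref{B1}. On $J_2$ we have $\dot\psi_*=h-t\dot h=0$ and $d\omega/d\vartheta\ge1/2$. Thus \eqref{shear} yields $\br{\sigma_1}{E_1}\ge c\lambda(\vartheta-\bar\vartheta)^2$. Consequently,
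\begin{equation}\label{F2}
\cB^0\ge c\lambda(\vartheta-\bar\vartheta)^2\quad\text{for all pairs}.
\end{equation}

It remains to control the last term in \eqref{Bsplit}. Recall that $\sigma_2(1)=E_2(1)=0$, since the fields are axial. If the pair is not mixed, \eqref{ends} therefore gives $\sigma_2\bar E_2\ge c(1-\xi)(1-\bar\xi)$. If it is mixed, \eqref{mixed} and the bound $1-\cos2\varphi\le\min\{2,4(1-\cos\varphi)\}$ give
\[
\tfrac12\cB^0+\sigma_1\bar E_1(1-\cos\varphi)+\tfrac12\sigma_2\bar E_2(1-\cos2\varphi)\ge1-\cos2\varphi .
\]
In both cases, the result follows from \eqref{Bsplit}, \eqref{dsplit}, \eqref{F1} and \eqref{F2}.
\end{proof}

\subsection{The nonlinear inequality}

From now on, $f,g,\psi$ and $\lambda>0$ are fixed as in Proposition~\ref{prop:lin}.

\begin{proposition}\label{prop:norm}
For each sufficiently small $\eps>0$, there is an admissible norm such that the fields of Lemma~\ref{lem:exact} satisfy $D\Phi(DX)=S$ in $\R^3\setminus\{0\}$.
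\end{proposition}

\begin{proof}
Let $Q(\theta)$ be the rotation for which $AGQ^T$ is symmetric and positive definite. Then $Q=I-\eps\Omega+O(\eps^2)$. Define the smooth fields
\[
\widehat G=w^{-1/q}GQ^T,\qquad \widehat S=w^{1/q-1}SQ^T\qquad\text{on }\R P^2 .
\]
The matrices $A\widehat G$ and $\widehat G^T\widehat S$ are symmetric, and $\widehat S:\widehat G=1$. In addition, $\widehat S:d\widehat G=0$, by \eqref{exact} and because $G^TS$ is symmetric while $(dQ^T)Q$ is skew. Using $w=\tr A-\eps(A:H+\tr\Gamma)+O(\eps^2)$ and \eqref{lin}, we obtain, in $C^1(S^2)$,
\begin{equation}\label{expand}
\begin{aligned}
(\tr A)^{1/q}\,\widehat G&=I-\eps(H-\Omega-\ell I)+O(\eps^2),\\
(\tr A)^{1-1/q}\,\widehat S&=A-\eps(\sigma+\ell_0A)+O(\eps^2).
\end{aligned}
\end{equation}
Here $\ell$ is a scalar function and $\ell_0$ is a constant. Since $\sigma$ is symmetric and traceless, integration along a shortest geodesic gives, for small $\eps$,
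\begin{equation}\label{N1}
1-\widehat S(\theta):\widehat G(\bar\theta)=\int_\theta^{\bar\theta}\big(\widehat S-\widehat S(\theta)\big):d\widehat G
=\frac{\eps^2\,\cB(\theta,\bar\theta)}{\tr A}+O(\eps^3d^2)\ge c\,\eps^2d^2 .
\end{equation}

Next we include the rotations. Let $P=\widehat G(\bar\theta)^T\widehat S(\theta)=A/\tr A+O(\eps)$. Its skew part equals that of $(\widehat G(\bar\theta)-\widehat G(\theta))^T\widehat S(\theta)$. This is $O(\eps^2d)$ by \eqref{expand}, because $(\widehat G(\bar\theta)-\widehat G(\theta))^TA$ is symmetric. For $R\in O(3)$, the symmetric part of $I-R$ is $\frac12(I-R)^T(I-R)$. Since $A$ is positive definite, we get
\[
P:(I-R)\ge c|I-R|^2-C\eps^2d\,|I-R| .
\]
Adding this to \eqref{N1}, we find that for small $\eps$ and all $R,\bar R\in O(3)$,
\begin{equation}\label{N2}
1-\big(\widehat S(\theta)R\big):\big(\widehat G(\bar\theta)\bar R\big)\ge c\big(\eps^2d^2+|R-\bar R|^2\big).
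\end{equation}

Add \eqref{N2} to the same inequality with the two points interchanged. Since $\widehat S$ is Lipschitz, we obtain $|\widehat G(\theta)R-\widehat G(\bar\theta)\bar R|\ge c_\eps(d+|R-\bar R|)$. Hence $(\theta,R)\mapsto\widehat G(\theta)R$ is a smooth embedding of $\R P^2\times O(3)$. By \eqref{N2}, its image $\cK$, with $\nu(\widehat GR):=\widehat SR$, satisfies the hypotheses of Lemma~\ref{lem:ext}. For the resulting norm, $G=w^{1/q}\widehat GQ$ gives $D\Phi(G)=w^{1-1/q}\widehat SQ=S$.
\end{proof}

\section{Loss of positivity and unique solvability}\label{sec:main}

We use the following form of Ball's global invertibility theorem.

\begin{lemma}[{\cite[Theorems 1 and 2]{Ball81}}]\label{lem:inv}
Let $u_0$ be a smooth orientation-preserving diffeomorphism of $\overline B$ onto its image, and let $B^*=u_0(B)$. Suppose that $v\in W^{1,p}(B;\R^3)$ with $p>3$, that $v=u_0$ on $\partial B$, that $\det Dv>0$ almost everywhere, and that $\int_B|(Dv)^{-1}|^q\det Dv\,dx<\infty$ with $q>3$. Then $v$ is a homeomorphism of $\overline B$ onto $\overline{B^*}$, and the change of variables formula holds for $v$. Moreover, $v^{-1}\in W^{1,q}(B^*;\R^3)$ and $D(v^{-1})=(Dv)^{-1}\circ v^{-1}$ almost everywhere.
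\end{lemma}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $p>3$ and $\kappa>0$. There exist a stored energy $W$, smooth on $\{\det F>0\}$ and satisfying {\rm(H1)--(H4)}, and a smooth orientation-preserving diffeomorphism $u_0$ of $\overline B$ onto its image, with the following properties.
\begin{enumerate}
\item Problem \eqref{energy} has exactly one minimizer $u$, and $I(u)<\infty$.
\item $u$ is a $C^1$ homeomorphism of $\overline B$ onto $u_0(\overline B)$. It is smooth away from the origin and positively homogeneous of some degree $\gamma\in(1,2)$.
\item $c|x|^{3(\gamma-1)}\le\det Du(x)\le C|x|^{3(\gamma-1)}$ in $B$. In particular, \eqref{positivity} fails.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a small $\eps\in(0,1/q)$, and let $X$, $S$ and $N$ be as in Proposition~\ref{prop:norm}. By \eqref{defX}, $X$ is homogeneous of degree $1-\eps$, and it is $O(\eps)$-close to the identity in $C^1(S^2)$. Hence $X/|X|$ is a diffeomorphism of $S^2$. It follows that $X$ is a homeomorphism of $\R^3$ and an orientation-preserving diffeomorphism of $\R^3\setminus\{0\}$.

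Set $u=X^{-1}$, which is homogeneous of degree $\gamma=1/(1-\eps)$. Let $u_0(x)=x+\chi(x)(u(x)-x)$, where $\chi$ is a fixed cutoff that vanishes near $0$ and equals $1$ near $\partial B$. This map is $C^1$-close to the identity, so it is a diffeomorphism. It agrees with $u$ on $\partial B$, and hence $u(B)=u_0(B)=B^*$. Properties (2) and (3) follow.

Since $Du$ is bounded on $B$, we can choose $\zeta$ in Proposition~\ref{prop:W} with $\zeta(|Du|)=0$ in $B$. Define $W$ by \eqref{defW}. As $q\eps<1$,
\[
I(u)=\int_{B^*}\Phi(DX)\,dy<\infty .
\]
Similarly, $S\in L^{q/(q-1)}(B^*)$. Since $|S|\le Cr^{-m}$ with $m<2$, the flux of $S$ through small spheres tends to zero. Thus $\dv S=0$ in the sense of distributions, including at the origin.

Now let $v\in\mathcal A$ have finite energy. By (H3) and \eqref{defW}, Lemma~\ref{lem:inv} applies. Then $\widetilde X=v^{-1}$ satisfies $\widetilde X-X\in W_0^{1,q}(B^*;\R^3)$, and the convexity of $\Phi$ yields
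\begin{align*}
I(v)&\ge\int_B\det Dv\ \Phi\big((Dv)^{-1}\big)\,dx=\int_{B^*}\Phi(D\widetilde X)\,dy\\
&\ge\int_{B^*}\Big(\Phi(DX)+S:D(\widetilde X-X)\Big)\,dy=I(u).
\end{align*}
Since $\Phi$ is strictly convex, equality forces $\widetilde X=X$, that is, $v=u$. This proves (1).
\end{proof}

\begin{remark}
The Piola stress $DW(Du)$ is divergence free away from the origin, and it is homogeneous of degree $-(q-2)(\gamma-1)>-2$. Hence $u$ is a weak solution of the Euler--Lagrange equations in all of $B$. It also belongs to $C^{1,\gamma-1}(\overline B)$. Thus, under (H1)--(H4), these two properties do not imply \eqref{positivity}, in contrast with the planar class studied in \cite{BOP1}.
\end{remark}

\begin{remark}
Any piecewise affine deformation of finite energy on a finite mesh satisfies \eqref{positivity}. For the energy of Theorem~\ref{main}, no such bound can be uniform along approximations that converge weakly to the minimizer in $W^{1,p}$, because the determinant is weakly continuous.
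\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the Jacobian of an energy minimizer in three-dimensional elasticity can vanish at an interior point. This happens for a homogeneous, frame-indifferent, polyconvex material with smooth injective boundary data, however large the exponents $p$ and $\kappa$ are. The joint convexity of the singular density reduces minimality and uniqueness to a single equilibrium equation for the inverse deformation. The existence of a suitable density follows from a strict convexity inequality along the gradient image of an axisymmetric field.

The stored energy is constructed for the purpose, and it is not one of the standard constitutive models. It can be taken transversely isotropic: the pair $(\cK,\nu)$ is equivariant under left multiplication by the orthogonal maps that preserve the $z$-axis, and one may also average over this group in Lemma~\ref{lem:ext}. Our argument does not decide whether \eqref{positivity} holds for fully isotropic materials, or in two dimensions.

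\end{document}
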